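\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Zeros of Hecke eigenforms]
{A direct proof that the zeros of Hecke eigenforms are equidistributed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, unconditional proof of Rudnick's theorem that the
zeros of cuspidal Hecke eigenforms of large weight are equidistributed
in the modular domain. The proof does not pass through
equidistribution of mass. Instead we construct one Fourier coefficient
which is much larger than its neighbours.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
This note is about the location of the zeros of a Hecke eigenform of
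large weight. Let $\Gamma=SL_2(\Z)/\{\pm I\}$ act on the upper
half-plane $\HH$, let $1/w(z)$ be the order of the stabilizer of $z$,
and let $dV=\frac3\pi\frac{dxdy}{y^2}$ be the hyperbolic probability
measure on $\Gamma\backslash\HH$. For a nonzero modular form $f$ of
weight $k$ and a function $F$ on $\Gamma\backslash\HH$, put
$$
Z_f(F)=\sum_{z\in\Gamma\backslash\HH}w(z)\ord_z(f)F(z).
$$
The total number of zeros is $\nu(f):=Z_f(1)=k/12-\ord_\infty(f)$.

In general the zeros need not spread out as $k$ grows: those of the
Eisenstein series stay on a single arc \cite{RSD}. Cuspidal Hecke
eigenforms behave differently.

\begin{thm}\label{thm:main}
The zeros of cuspidal Hecke eigenforms $f$ for $SL_2(\Z)$ become
equidistributed with respect to $dV$ as the weight $k$ tends to
infinity. More precisely, for $F\in C_c^\infty(\Gamma\backslash\HH)$,
$$
\frac{Z_f(F)}{\nu(f)}=\int_{\Gamma\backslash\HH}F\,dV
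+O_F\big((\log k)^{-1/10}\big).
$$
\end{thm}

By approximation from above and below, the proportion of zeros in any
compact set with boundary of measure zero tends to the volume of that
set. The exponent $1/10$ has not been optimized.

\subsection{}
Rudnick \cite{Rudnick} proved the equidistribution of zeros under the
Generalized Riemann Hypothesis. Following Nonnenmacher and Voros
\cite{NV} and Shiffman and Zelditch \cite{SZ}, he deduced it from
equidistribution of the mass $y^k|f|^2dV$, which follows from GRH by
the Rankin--Selberg method and Watson's triple product formula
\cite{Watson}. Holowinsky and Soundararajan \cite{HS} later proved
equidistribution of mass unconditionally, by combining these formulas
with weak subconvexity, a sieve for shifted convolution sums, and the
theory of the symmetric square $L$-function.

Lester, Matom\"aki and Radziwi{\l}{\l} \cite{LMR} made this route
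effective, saving a small power of $\log k$. They pointed out that for
the zeros one only needs to know that the mass of a fixed disc is not
exponentially small in $k$, and left open how to take advantage of
this. We prove a lower bound of this kind directly. Our argument does
not give equidistribution of mass.

\subsection{}
Put $\kappa=(k-1)/2$ and normalize the eigenform so that
$$
f(z)=\sum_{n\ge1}\lambda(n)n^{\kappa}e^{2\pi inz},\qquad\lambda(1)=1.
$$
Set $\lambda(n)=0$ for $n\le0$. By Hecke's theory
\cite[Ch.~VII]{Serre} and Deligne's bound \cite{Deligne}, the function
$\lambda$ is real and multiplicative, and
\begin{equation}\label{hecke}
\lambda(p^2)=\lambda(p)^2-1\quad(p\text{ prime}),\qquad
|\lambda(n)|\le d(n),
\end{equation}
where $d(n)$ is the number of divisors of $n$. The only other
substantial result that we quote is the classical prime number theorem
for arithmetic progressions. From these we obtain an isolated
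coefficient.

\begin{thm}\label{thm:peak}
Let $\lambda$ be a real multiplicative function satisfying
\eqref{hecke}. Let $N$ exceed a suitable absolute constant, and put
$\eta=(\log N)^{-1/20}$. Then there is an integer $n$ with
$N<n\le(1+\eta)^2N$ such that $|\lambda(n)|\ge1/4$ and
\begin{equation}\label{peak}
\sum_{j\ne0}e^{1-\sqrt{\eta|j|}}\,|\lambda(n+j)|\le\tfrac12|\lambda(n)|.
\end{equation}
\end{thm}

The reason is that $|\lambda(q)|$ and $|\lambda(q^2)|$ cannot both be
near $1$ for a prime $q$. So either there are many small primes at
which $|\lambda|$ is large, and we put them into $n$, or there are
many small prime powers at which $|\lambda|$ is small, and we put them
into the neighbours of $n$.

An isolated coefficient can be detected by integrating $f$ over any
short horizontal segment at height $\kappa/(2\pi n)$. So $f$ cannot be
small on the whole of such a segment, and the sub-mean value
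inequality then gives Theorem~\ref{thm:main}.
Sections~\ref{sec:potential} and~\ref{sec:deduction} contain this
deduction, and Section~\ref{sec:peak} proves Theorem~\ref{thm:peak}.

\subsection{}
Several of the ingredients have been used before.
Lemma~\ref{lem:potential} is a variant of \cite[Theorem~2.1]{LMR} and
of the subharmonic lemma of Benatar, Borichev and Sodin \cite{BBS},
who study zeros of Taylor series and derive the required lower bounds
from correlations of the coefficients. Ghosh and Sarnak \cite{GS} use
the heights $\kappa/(2\pi n)$ high in the cusp, where a single term
controls the Fourier series. That an isolated coefficient is felt on
every arc is the principle behind gap theorems for natural boundaries;
see \cite{BS}. Bilu, Deshouillers, Gun and Luca \cite{BDGL} prescribe
the relative sizes of consecutive coefficients of a \emph{fixed} form
using congruences, a sieve and the Sato--Tate law, whereas we need
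$n\asymp k$ uniformly in the form. The idea of exploiting the
deviation of $|\lambda(q)|$ from $1$, and ignoring signs, is
Holowinsky's \cite{Holowinsky}. Choosing between $p$ and $p^2$ to keep
an eigenvalue away from zero is familiar from amplification \cite{IS}.

\section{Potential theory}\label{sec:potential}

\subsection{A criterion for equidistribution}
Distances and discs $B(z,r)$ are Euclidean, and $u^+=\max(u,0)$.

\begin{lem}\label{lem:potential}
For each $F\in C_c^\infty(\Gamma\backslash\HH)$ there are a compact
set $K\subset\HH$ and $r_0>0$ with the following property. Let $g$ be
a nonzero modular form, let $\kappa>0$, and put
$u=\kappa^{-1}\log(y^\kappa|g|)$. Suppose that $0<r\le r_0$,
$\epsilon\ge0$, and every point of $K$ is within distance $r$ of a
point where $u\ge-\epsilon$. Then
$$
\Big|\frac6\kappa Z_g(F)-\int_{\Gamma\backslash\HH}F\,dV\Big|
\ll_F r^2+\epsilon+\int_Ku^+\,dxdy .
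$$
\end{lem}

\begin{proof}
Choose $\psi\ge0$ in $C_c^\infty(\HH)$ so that
$\Psi=\sum_{\gamma\in\Gamma}\psi\circ\gamma$ is positive on the
support of $F$. Then $\phi=F\psi/\Psi$, extended by zero, lies in
$C_c^\infty(\HH)$, and $F=\sum_\gamma\phi\circ\gamma$. Unfolding gives
$Z_g(F)=\sum_{z\in\HH}\ord_z(g)\phi(z)$ and
$\int_{\Gamma\backslash\HH}F\,dV=\int_\HH\phi\,dV$. With
$\Delta=\partial_x^2+\partial_y^2$ we have, as distributions,
$$
\Delta u=\frac{2\pi}\kappa\sum_{z\in\HH}\ord_z(g)\delta_z-\frac1{y^2}.
$$
Testing against $\phi$ gives the identity used in \cite{Rudnick}:
\begin{equation}\label{green}
\frac6\kappa Z_g(F)-\int_{\Gamma\backslash\HH}F\,dV
=\frac3\pi\int_\HH u\,\Delta\phi\,dxdy .
\end{equation}
So it suffices to bound the integral of $|u|$ over $\supp\phi$.

Let $K$ be the closed $3r_0$-neighbourhood of $\supp\phi$, with $r_0$
so small that $K\subset\HH$. Take a maximal $r$-separated set
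$\{z_i\}$ in $\supp\phi$, and points $\zeta_i$ with
$|\zeta_i-z_i|\le r$ and $u(\zeta_i)\ge-\epsilon$. The discs
$B_i=B(\zeta_i,2r)$ cover $\supp\phi$, lie in $K$, and have bounded
overlap. The function $\log|g|$ is subharmonic, and by Taylor's
formula the mean of $\log y$ over $B_i$ differs from its value at the
centre by $O_K(r^2)$. Hence the mean of $u$ over $B_i$ is at least
$-\epsilon-O_K(r^2)$. Since $|u|=2u^+-u$,
$$
\int_{B_i}|u|\,dxdy\le2\int_{B_i}u^+\,dxdy
+\big(\epsilon+O_K(r^2)\big)\operatorname{area}(B_i).
$$
Summing over $i$ proves the lemma.
\end{proof}

\subsection{Masses and zeros}
Although we do not need it, the lemma also yields Rudnick's criterion
\cite[Theorem~2]{Rudnick}: if cusp forms $f_k$ of weight $k$ satisfy
$\nu(f_k)\sim k/12$, and $y^k|f_k|^2dV\to c\,dV$ against compactly
supported test functions for some $c>0$, then their zeros are
equidistributed.

Indeed, take $g=f_k$ and use $k/2$ for $\kappa$. Then
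$u^+\le y^k|f_k|^2/k$, so $\int_Ku^+\,dxdy=O(1/k)$. Fix a small $r$
and cover $K$ by finitely many discs of diameter $r$. For large $k$
each contains a point with $y^k|f_k|^2\ge c/2$, so we may take
$\epsilon=O(1/k)$. Now let $k\to\infty$ and then $r\to0$.

\section{An isolated coefficient forces the zeros to equidistribute}
\label{sec:deduction}

We deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:peak}. Return
to the eigenform $f$ and to $\kappa=(k-1)/2$. Fix $F$, and let $K$ be
as in Lemma~\ref{lem:potential}. We work with the multiple
$g=(2\pi e/\kappa)^\kappa f$, for which
\begin{equation}\label{fourier}
y^\kappa g(x+iy)=\sum_{m\ge1}\lambda(m)\,
W\Big(\frac{2\pi my}\kappa\Big)e^{2\pi imx},
\qquad W(t)=(te^{1-t})^\kappa .
\end{equation}
Note that $W(1)=1$ and $0\le W(t)\le te^{1-t}\le1$ for $t\ge0$.

\subsection{The upper bound}
Using $|\lambda(m)|\le m$ in \eqref{fourier}, we find that on $K$
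\begin{equation}\label{upper}
y^\kappa|g(z)|\ll\frac y\kappa\sum_{m\ge1}m^2e^{-2\pi my/\kappa}\ll_K k^2 .
\end{equation}

\subsection{The lower bound}
Let $x_0+iy_0\in K$ and let $k$ be large. Apply Theorem~\ref{thm:peak}
with $N=\kappa/(2\pi y_0)$, and put $y_1=\kappa/(2\pi n)$. Then
$|y_1-y_0|\le2\eta y_0$.

We average over $x$ near $x_0$ using the standard infinite convolution
of box functions (cf.\ \cite[\S1.3]{Hormander}). Let $U_1,U_2,\dots$
be independent and uniformly distributed on $[-1,1]$, and set
$$
\xi=x_0+\frac\eta2\sum_{h\ge1}\frac{U_h}{h^2}.
$$
Then $|\xi-x_0|\le\eta$. For $j\ne0$,
$$
\big|\E\,e^{2\pi ij\xi}\big|
=\prod_{h\ge1}\Big|\frac{\sin(\pi\eta j/h^2)}{\pi\eta j/h^2}\Big|
\le e^{1-\sqrt{\eta|j|}},
$$
because all factors are at most $1$, and those with
$h\le\sqrt{\eta|j|}$ are at most $1/\pi<1/e$. At height $y_1$ the
$n$-th term of \eqref{fourier} has weight $W(1)=1$, and the others
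have weight at most $1$. Therefore
$$
\Big|\E\big[y_1^\kappa g(\xi+iy_1)e^{-2\pi in\xi}\big]\Big|
\ge|\lambda(n)|-\sum_{j\ne0}e^{1-\sqrt{\eta|j|}}|\lambda(n+j)|
\ge\frac18 .
$$
So there is a point with $y^\kappa|g|\ge1/8$ whose distance from
$x_0+iy_0$ is at most $(1+2y_0)\eta\ll_K(\log k)^{-1/20}$.

\subsection{Proof of Theorem~\ref{thm:main}}
By the lower bound, Lemma~\ref{lem:potential} applies for large $k$
with $r\ll_K(\log k)^{-1/20}$ and $\epsilon=(\log8)/\kappa$. By
\eqref{upper}, $u^+\ll_K(\log k)/k$ on $K$. Hence
$$
\frac{12}{k-1}Z_f(F)=\int_{\Gamma\backslash\HH}F\,dV
+O_F\big((\log k)^{-1/10}\big).
$$
Since $\lambda(1)=1$, we have $\nu(f)=k/12-1$, and the theorem
follows. \qed

\section{Proof of Theorem~\ref{thm:peak}}\label{sec:peak}

\subsection{Preliminaries}
We use the prime number theorem for progressions in Page's form
\cite[Ch.~20]{Davenport}. There is an absolute $c>0$, and for each
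large $x$ an integer $q_1(x)>(\log x)^{2/3}$, such that
\begin{equation}\label{page}
\sum_{\substack{p\le x\\p\equiv b\bmod Q}}\log p
=\frac x{\varphi(Q)}+O\big(xe^{-c\sqrt{\log x}}\big)
\end{equation}
whenever $(b,Q)=1$, $Q\le e^{\sqrt{\log x}}$ and $q_1(x)\nmid Q$.

In this section $N$ is large and all implied constants are absolute.
Set
$$
L=\log N,\qquad R=\lceil L^{1/10}\rceil,\qquad J=L^5,\qquad
T=\lceil(\log L)^2\rceil .
$$
Let $\Omega_Q(m)$ be the number of prime factors of $m$ which do not
divide $Q$, counted with multiplicity. If $(m,Q)=1$ then
$|\lambda(m)|\le d(m)\le2^{\Omega_Q(m)}$.

\subsection{The small primes}
We construct positive integers $D,Q\le e^{6R^4}$ and a reduced class
$b\bmod Q$ such that $|\lambda(D)|\ge1$ and, for all $n>N$ with
$n\equiv Db^2\bmod Q$,
\begin{equation}\label{neighbours}
|\lambda(n+j)|\le2^{\Omega_Q(n+j)}|\lambda(D)|\cdot
\begin{cases}(5/6)^R,&0<|j|\le R,\\ 1,&R<|j|\le J.\end{cases}
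\end{equation}
We also arrange that \eqref{page} applies to $Q$ at both $x=X$ and
$x=(1+\eta)X$, where $X=\sqrt{N/D}$.

\medskip\noindent
\emph{Case i: at least $R$ primes $q\le e^{R^2}$ have
$|\lambda(q)|\ge6/5$.}
Let $D$ be the product of $R$ of them, and take $Q=b=1$. Then
$|\lambda(D)|\ge(6/5)^R$, which gives \eqref{neighbours}.

\medskip\noindent
\emph{Case ii: there are fewer than $R$ such primes.}
Take $D=1$. From the primes $q\le e^{R^2}$ discard those with
$|\lambda(q)|\ge6/5$ and those with $q\le2J$. To avoid the exceptional
moduli in the usual way, discard also one prime factor of each of
$q_1(X)$ and $q_1((1+\eta)X)$. For each remaining $q$ there is
$a_q\in\{1,2\}$ with
$$
|\lambda(q^{a_q})|\le5/6,
$$
since $5/6<|\lambda(q)|<6/5$ implies $|\lambda(q)^2-1|<1/2$.

Let $0<|j|\le R$. We may apply \eqref{page} with $x=e^{R^2}$ and
modulus $4|j|\le4R<q_1(x)$. It gives $\gg e^{R^2}/R^3$ primes
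$q\le e^{R^2}$ with $q\equiv1\bmod4|j|$, and only $O(J)$ primes were
discarded. So we can choose pairwise disjoint sets $S_j$,
$0<|j|\le R$, each consisting of $R$ remaining primes
$q\equiv1\bmod4|j|$. By quadratic reciprocity $-j$ is a nonzero square
modulo each $q\in S_j$.

Let $Q$ be the product of the cubes of these $2R^2$ primes, so that
$Q\le e^{6R^4}$. Hensel's lemma and the Chinese remainder theorem
give $b$ coprime to $Q$ with
$$
b^2+j\equiv q^{a_q}\bmod q^3\qquad(0<|j|\le R,\ q\in S_j).
$$
Suppose $n\equiv b^2\bmod Q$ and $q\in S_j$. Then $q^{a_q}$ is the
exact power of $q$ dividing $n+j$, and since $q>2J$, it divides no
other $n+j'$ with $|j'|\le J$. Now \eqref{neighbours} follows by
multiplicativity.

\subsection{The large primes}
In both cases $\log(DQ)\ll L^{2/5}$, so $\log X\sim L/2$ and
$e^{-c\sqrt{\log X}}=o(\eta/Q)$. By \eqref{page}, the set $\mathcal P$
of primes $p\equiv b\bmod Q$ in $(X,(1+\eta)X]$ has size
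$$
\#\mathcal P\gg\frac{\eta X}{QL}\ge\frac X{QL^2}.
$$
None of these primes divides $D$, because $X>D$.

If $|\lambda(p)|<1/2$ for at least half of the $p\in\mathcal P$, let
$\mathcal P'$ consist of those primes and put $P(t)=Dt^2$. For them
$|\lambda(p^2)|>3/4$ by \eqref{hecke}. Otherwise fix
$p_0\in\mathcal P$ with $|\lambda(p_0)|\ge1/2$, let $\mathcal P'$
consist of the other $p\in\mathcal P$ with $|\lambda(p)|\ge1/2$, and
put $P(t)=Dp_0t$. Either way $\#\mathcal P'\gg X/(QL^2)$, and for each
$p\in\mathcal P'$ the integer $n=P(p)$ satisfies
\begin{equation}\label{candidate}
N<n\le(1+\eta)^2N,\quad n\equiv Db^2\bmod Q,\quad
|\lambda(n)|\ge\tfrac14|\lambda(D)|\ge\tfrac14 .
\end{equation}

\subsection{The choice of $n$}
For $X<t\le2X$ and $|j|\le J$ we have $0<P(t)+j\le5N\le X^3$. Also
$Q\le\sqrt X$. By the elementary Lemma~\ref{lem:count} below, the
number of $p\in\mathcal P'$ for which $\Omega_Q(P(p)+j)\ge6T$ for some
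$0<|j|\le J$ is
$$
\ll J^2L^6\Big(\frac23\Big)^T\frac XQ=o\Big(\frac X{QL^2}\Big).
$$
So there is an $n$ satisfying \eqref{candidate} with
$\Omega_Q(n+j)<6T$ for all $0<|j|\le J$.

It remains to check \eqref{peak} for this $n$. For $|j|>R$ we have
$\eta\ge|j|^{-1/2}$, and so $\sqrt{\eta|j|}\ge|j|^{1/4}$. For
$|j|\le J$ we use \eqref{neighbours}, and for $|j|>J$ the trivial
bound $|\lambda(n+j)|\le4N+|j|\le4e^{|j|^{1/5}}+|j|$. This gives
\begin{multline*}
\frac1{|\lambda(n)|}\sum_{j\ne0}e^{1-\sqrt{\eta|j|}}|\lambda(n+j)|\\
\ll2^{6T}\Big(R\,(5/6)^R+Je^{-R^{1/4}}\Big)
+\sum_{j>J}\big(e^{j^{1/5}}+j\big)e^{-j^{1/4}} .
\end{multline*}
The first term tends to zero as $N\to\infty$, because
$T\ll(\log L)^2$ and $R\ge L^{1/10}$. The second is the tail of a
convergent series. Hence \eqref{peak} holds once $N$ exceeds an
absolute constant. \qed

\appendix

\section{Polynomial values with many prime factors}

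The proof below replaces a polynomial value by a small divisor of it,
a device going back to van der Corput and Erd\H{o}s (see
\cite{Erdos}), and then applies Rankin's trick.

\begin{lem}\label{lem:count}
Let $a,Q,T$ be positive integers, $j$ a nonzero integer,
$s\in\{1,2\}$ and $X\ge\max(2,Q^2)$. Suppose that $0<at^s+j\le X^3$
for $X<t\le2X$. Then the number of integers $t\in(X,2X]$ in a given
class modulo $Q$ with $\Omega_Q(at^s+j)\ge6T$ is
$$
\ll|j|\,(\log X)^6\Big(\frac23\Big)^T\frac XQ ,
$$
with an absolute implied constant.
\end{lem}

\begin{proof}
We first show that $at^s+j$ has at most $|j|4^{\omega(m)}$ roots
modulo $m$, where $\omega(m)$ is the number of distinct primes
dividing $m$. It suffices to show that there are at most $4\ell^v$
roots modulo a prime power $\ell^\alpha$, where $\ell^v\,\|\,j$. This
is trivial if $\alpha\le v$. If $\alpha>v$, every root has
$\ell^v\,\|\,at^s$, which determines the exact power $\ell^\beta$
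dividing $t$. The congruence then prescribes the $s$-th power of the
unit $t/\ell^\beta$ modulo $\ell^{\alpha-v}$. So $t$ lies in at most
four classes modulo $\ell^{\alpha-v}$, as required.

Now suppose $\Omega_Q(at^s+j)\ge6T$, and let $m$ be the product of the
$T$ smallest of the prime factors being counted. Then $m$ divides
$at^s+j$, is coprime to $Q$, and satisfies $m^6\le X^3$. Thus
$mQ\le X$, so each root modulo $m$ accounts for at most $2X/(mQ)$
values of $t$. The number in question is therefore at most
$$
\frac{2|j|X}Q\sum_{\substack{m\le X\\ \Omega_1(m)=T}}\frac{4^{\omega(m)}}m
\le\frac{2|j|X}Q\Big(\frac23\Big)^T
\prod_{\substack{\ell\le X\\ \ell\text{ prime}}}
\Big(1+4\sum_{\alpha\ge1}\Big(\frac3{2\ell}\Big)^\alpha\Big).
$$
Each factor is $1+6/\ell+O(1/\ell^2)$, so the product is
$\ll(\log X)^6$ by Mertens' estimate.
\end{proof}

\end{document}
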